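\documentclass[a4paper]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ex}{\mathbf E}
\newcommand{\Prb}{\mathbf P}
\newcommand{\OO}{\mathcal O}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ev}{\mathbf e}
\newcommand{\wt}{\widetilde}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Mp}{\operatorname{Mp}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\eop}{\hspace*{\fill} $\Box$}

\theoremstyle{break}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\numberwithin{equation}{section}

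\begin{document}

\begin{center}
{\Large\bf The positive modular forms of weight less than $1$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{1cm}
\noindent
The theta function of a positive-definite even lattice has non-negative coefficients and transforms under the Weil representation. We prove a converse in small weight. If a cofinite Fuchsian group has a non-zero modular form of real weight $0<k<1$ with non-negative coefficients, for any unitary multiplier system or representation, then the group is arithmetic, $k=1/2$ and the form is a linear combination of unary theta series. We deduce results on Jacobi forms and on sign changes.

\vspace*{1cm}
\begin{tabular}{rl}
1 & Introduction \\
2 & Modular forms of real weight \\
3 & Constant terms \\
4 & Denominators of cusps \\
5 & Sums of cusps \\
6 & Types \\
7 & The main theorem \\
8 & Applications
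\end{tabular}
\vspace*{8mm}

\section{Introduction}

The theta function of a positive-definite even lattice of rank $n$ has two basic properties. Its coefficients are non-negative, because they count vectors, and it is a modular form of weight $n/2$ for the Weil representation \cite{W}. The modular forms of the two smallest weights for this representation are known. Those of weight $0$ are the invariants, which M\"uller and Scheithauer \cite{MS} have obtained by induction from $5$ fundamental ones. Those of weight $1/2$ are linear combinations of unary theta series by the theorem of Serre and Stark \cite{SS} (see \cite{Sk} for the vector-valued case). Both results take the Weil representation, or at least a congruence subgroup, as given. Here we show that between the weights $0$ and $1$ this is unnecessary. Non-negativity of the coefficients forces the group to be arithmetic, the weight to be $1/2$ and the representation to come from the Weil representation.

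To state the result let $\Gamma\subset\SL_2(\R)$ be a discrete subgroup of finite covolume with a cusp at $\infty$. By a modular form of real weight $k$ for $\Gamma$ we mean a component of a holomorphic vector-valued modular form for a finite-dimensional unitary representation of the inverse image of $\Gamma$ in the universal cover of $\SL_2(\R)$. The image of the representation may be infinite. The definition includes all forms with a unitary multiplier system on a subgroup of finite index. There are such forms for every $\Gamma$ and every $k>0$, for example the powers of the eta function of $\Gamma$. Each of them has an expansion
\[ f(\tau)=\sum_{\lambda\geq 0}a(\lambda)e(\lambda\tau) \]
where $e(x)=e^{2\pi i x}$. We call $f$ {\em positive} if $f\neq 0$, the $a(\lambda)$ are real and at most finitely many of them are negative. A unary theta series is a function $\sum_{\alpha\in\gamma+L}e(\tau\alpha^2/2)$ where $L$ is a positive-definite even lattice of rank $1$ and $\gamma\in L'$. We prove (see Theorem \ref{main}):

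\medskip

{\em Let $f$ be a positive modular form of weight $0<k<1$ for $\Gamma$. Then $k=1/2$. After a rescaling $\tau\mapsto t\tau$ with $t>0$ the group $\Gamma$ is commensurable with $\SL_2(\Z)$ and $f$ is a finite linear combination of unary theta series.}

\medskip

We compare this with earlier work. Knopp, Kohnen and Pribitkin \cite{KKP} showed that cusp forms of positive real weight with a unitary multiplier system are not positive if $0$ and $\infty$ are cusps. Their argument uses that the $L$-function has no pole, so it does not apply to other forms. Calegari, Dimitrov and Tang \cite{CDT} showed that a modular form on a subgroup of finite index in $\SL_2(\Z)$ is a congruence form if its coefficients are integers. Our theorem is an archimedean counterpart in small weight, in which neither the coefficients nor the group are assumed to have any arithmetic property. Rigidity results of a related kind are known for summation formulas \cite{LO} and for conformal field theories of central charge $1$ \cite{EL}.

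Some bound on the weight is needed. If $g$ is a non-congruence cusp form of weight $4$ with a real expansion in powers of $e(\tau/w)$, then $E_4(\tau/w)+\varepsilon g(\tau)$ is positive for small $\varepsilon$. We do not determine the largest range in which positivity implies the congruence property. In particular the case $k=1$ remains open.

The proof is based on the function
\[ \kappa(x)=\lim_{y\to 0}y^kf(x+iy)\, , \]
which for a theta series is a normalised Gauss sum. It is supported on the cusps, and it is a positive definite function on $\R$ if $f$ is positive. For $k<1$ it decays so slowly that sums of cusps must often be cusps of small height. If $\Gamma$ is not arithmetic, we specialise it to a number field. By Furstenberg's theorem on Lyapunov exponents the denominator ideal of a typical cusp is then larger than its height by a power. A sum of cusps inherits the partial fractions of its summands, and super-approximation \cite{SG} shows that there are too few cusps with these partial fractions. If $\Gamma$ is arithmetic, $\kappa$ is essentially the Fourier transform of a measure on $\hat\Z$, and we show that the autocorrelation of $\kappa$ is the Fourier transform of a singular measure. Hence $f$ is correlated with infinitely many of its rational translates. The congruence subgroup property of $\SL_2(\Z[1/p])$ and Moore's determination of the metaplectic kernel leave only the theta multiplier. This last step adapts arguments of Serre and Berger \cite{Be} and of Deligne \cite{D}.

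One consequence is the following (see Theorem \ref{jacobi}):

\medskip

{\em Let $L$ be a positive-definite even lattice of rank $n$ and $\phi\neq0$ a Jacobi form of index $L$ and real weight $k<n/2+1$ with non-negative coefficients, for any subgroup of finite index in $\SL_2(\Z)$ and any unitary multiplier system. Then $k$ is $n/2$ or $(n+1)/2$ and $\phi$ is a linear combination of restrictions of Jacobi theta functions of lattices of rank $2k$.}

\medskip

Section 2 contains the definitions and two equidistribution results, and Section 3 introduces the function $\kappa$. In Sections 4 and 5 we exclude the non-arithmetic groups. In Section 6 we determine the multiplier systems which are stable under a large subgroup of $\SL_2(\Q)$. The main theorem is proved in Section 7. The last section applies it to vector-valued modular forms, Jacobi forms and sign changes.

\section{Modular forms of real weight}

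In this section we fix our notation and collect some general facts on modular forms for unitary representations.

\medskip

Let $G=\SL_2(\R)$. Its universal cover $\wt G$ consists of the pairs $(g,\omega)$ where $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in G$ and $\omega$ is a holomorphic logarithm of $c\tau+d$ on the upper half plane $\mathcal H$. It acts in weight $k\in\R$ by
\[ F|(g,\omega)\,(\tau)=e^{-k\omega(\tau)}F(g\tau)\, . \]
The kernel of $\wt G\to G$ is generated by $z=(1,2\pi i)$. We write $T^x$ for $\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and for its lift with $\omega=0$, and $\wt H$ for the inverse image of a subgroup $H\subset G$.

Let $\Gamma\subset G$ be discrete of finite covolume with a cusp at $\infty$. A holomorphic function $f$ on $\mathcal H$ is a {\em modular form of weight $k$} for $\Gamma$ if
\begin{itemize}
\item[i)] the functions $f|\gamma$, $\gamma\in\wt\Gamma$, span a finite-dimensional space $V_f$ which has a $\wt\Gamma$-invariant scalar product,
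\item[ii)] $f|g$ is bounded on $\operatorname{Im}\tau\geq1$ for all $g\in\wt G$ such that $g\infty$ is a cusp.
\end{itemize}
These functions form a vector space $M_k(\Gamma)$. It depends only on the commensurability class of $\Gamma$, because induction and passage to subquotients preserve unitarity. The stabiliser of a cusp is diagonalisable on $V_f$. Hence for $F\in V_f$ and $g$ as in ii) we have $F|g=\sum_{\lambda\geq0}b(\lambda)e(\lambda\tau)$ where $\lambda$ runs through finitely many arithmetic progressions. We put
\[ \ell_g(F)=b(0)\, . \]
Then $\ell_{\gamma g}(F)=\ell_g(F|\gamma)$. We call $f$ a cusp form if all $\ell_g$ vanish on $V_f$. When only absolute values matter we do not distinguish between an element of $G$ and its lifts.

Choose a set $\Lambda\subset\R^2\backslash\{0\}$ which is stable under $\pm\Gamma$ and consists of one pair $\pm v$ on each line corresponding to a cusp. The {\em height} of a finite cusp $x=a/c$ with $(a,c)\in\Lambda$ is $h(x)=|c|$. For $\SL_2(\Z)$ we take the primitive vectors, so that $h(x)$ is the denominator of $x$. By Shimizu's lemma $|\det(v,w)|\gg1$ for non-proportional $v,w\in\Lambda$. It follows that $h\gg 1$, that $\Lambda$ has $O(H^2)$ elements of norm at most $H$ and that a bounded interval $J$ contains $O(H^2)$ cusps of height at most $H$. So for $0<k<1$ every finite set $X$ of cusps in $J$ satisfies
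\begin{equation}\label{rearr}
\sum_{x\in X}h(x)^{-k}\ll_J|X|^{1-k/2}\, .
\end{equation}

\begin{prp}\label{neumann}
Let $f\in M_k(\Gamma)$ and let $\ell$ be a non-zero linear form on $V_f$. Then $\{\gamma\in\Gamma\,|\,\ell(f|\gamma)\neq0\}$ is not contained in a finite union of cosets of subgroups of infinite index.
\end{prp}
{\em Proof:} Choose a basis $f|\gamma_1,\dots,f|\gamma_d$ of $V_f$. For each $\gamma$ the $f|\gamma_i\gamma$ are again a basis. Hence $d$ translates of the given set cover $\Gamma$. But a group is not a finite union of cosets of subgroups of infinite index \cite{N}. \eop

\medskip

Let $W$ be a finite-dimensional unitary representation of $\Gamma$. The square-integrable $\Gamma$-equivariant maps $G\to W$ form a unitary representation of $G$. Its invariant vectors are the constant maps with values in $W^{\Gamma}$. On their orthogonal complement all matrix coefficients vanish at infinity by the theorem of Howe and Moore \cite{HM}. We need two standard consequences.

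\begin{prp}\label{rankin}
Let $f=\sum a(\lambda)e(\lambda\tau)$ be a non-zero cusp form of weight $k>0$. Then $\sum_{\lambda\leq X}|a(\lambda)|^2\sim cX^k$ for some $c>0$.
\end{prp}
{\em Proof:} Let $W$ be the space of sesquilinear forms on $V_f$. The formula
\[ \Psi(g)(F,F')=(F|g)(i)\,\overline{(F'|g)(i)} \]
defines a bounded, uniformly continuous, equivariant map $\Psi:G\to W$. We thicken a closed horocycle in the usual way and apply the decay of matrix coefficients. This shows that the mean of $y^kF(x+iy)\overline{F'(x+iy)}$ over $x\in\R$ converges for $y\to0$ to the $G$-invariant part of $\Psi$. The limit is a $\Gamma$-invariant positive semi-definite form on $V_f$. Its trace is the mean of the trace of $\Psi$ over $\Gamma\backslash G$, which is positive. Its radical is therefore a proper invariant subspace and does not contain $f$. So $y^k\sum|a(\lambda)|^2e^{-4\pi\lambda y}$ has a positive limit, and Karamata's Tauberian theorem gives the statement. \eop

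\begin{prp}\label{farey}
Let $W$ be a finite-dimensional unitary representation of $\SL_2(\Z)$ and $w$ an equivariant map from the primitive vectors of $\Z^2$ to $W$. Then all limit points of
\[ C^{-2}\sum_{\substack{0\leq a<c\leq C\\ \gcd(a,c)=1}}w(a,c) \]
for $C\to\infty$ are invariant under $\SL_2(\Z)$.
\end{prp}
{\em Proof:} The map $w$ is bounded. Hence each weak limit point of the measures $C^{-2}\sum_v w(v)\delta_{v/C}$ on $\R^2$ has a bounded equivariant density $\Psi$. The map $g\mapsto\Psi(g\binom10)$ is a vector in the above representation of $G$ which is fixed by all $T^x$. It is therefore fixed by $G$, so $\Psi$ is constant with an invariant value. Now integrate over the triangle $0\leq a<c\leq1$. \eop

\section{Constant terms}

In this section we combine the constant terms of a modular form into a function on $\R$ and show that it is positive definite if the form is positive. We assume that $k>0$.

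\begin{prp}\label{kappa}
Let $f\in M_k(\Gamma)$. The limit
\[ \kappa_f(x)=\lim_{y\to0}y^kf(x+iy) \]
exists for all $x\in\R$ and vanishes unless $x$ is a cusp. If $g\in\wt G$ has first column $(a,c)$ and $a/c$ is a finite cusp, then
\[ \ell_g(f)=\varepsilon_g|c|^k\kappa_f(a/c) \]
where $\varepsilon_g$ has absolute value $1$ and is independent of $f$. In particular $\kappa_f(x)\ll h(x)^{-k}$ for all finite cusps $x$. If $\kappa_f=0$, then $f$ is a cusp form.
\end{prp}
{\em Proof:} For $\tau=-d/c+iY$ we have $c\tau+d=icY$ and $g\tau=a/c+i/(c^2Y)$. Letting $Y\to\infty$ we obtain the formula for $\ell_g(f)$. The bound follows because the norm of $\ell_{\gamma g}$ on $V_f$ does not depend on $\gamma\in\Gamma$.

Let $F_1,\dots,F_d$ be an orthonormal basis of $V_f$. For $\tau=x+iy$ we have
\[ y^k\sum_j|F_j(\tau)|^2\ll\max_{(a,c)\in\Lambda}\Big(\frac{y}{|c\tau-a|^2}\Big)^k \]
since both sides are $\Gamma$-invariant and the estimate holds on a fundamental domain. Hence $y^kf(\tau)\ll\max\,(y/|c\tau-a|)^k$. Suppose $x$ is not a cusp. The terms with $|c|>H$ are at most $H^{-k}$. The others tend to $0$ uniformly as $y\to0$, because the cusps of height at most $H$ have positive distance from $x$. So $\kappa_f(x)=0$.

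If $\kappa_f=0$, then $\ell_g(f|\gamma)=0$ unless $\gamma g\infty=\infty$. Proposition \ref{neumann} implies that $\ell_g$ vanishes on $V_f$. \eop

\begin{prp}\label{posdef}
Let $f\in M_k(\Gamma)$ be positive. Then $\kappa_f$ is a positive definite function on the discrete group $\R$ and $\kappa_f(0)>0$.
\end{prp}
{\em Proof:} We may omit the finitely many negative terms in
\[ \kappa_f(x)=\lim_{y\to0}y^k\sum_\lambda a(\lambda)e^{-2\pi\lambda y}e(\lambda x)\, . \]
Hence $\kappa_f$ is positive definite and $|\kappa_f(x)|\leq\kappa_f(0)$. Suppose $\kappa_f(0)=0$. Then $f$ is a cusp form, so $y^{k/2}f(iy)$ is bounded. Since $f$ is positive, this gives $\sum_{\lambda\leq X}|a(\lambda)|\ll X^{k/2}$. Proposition \ref{rankin} implies $\max_{\lambda\leq X}|a(\lambda)|=o(X^{k/2})$. Together these estimates give $\sum_{\lambda\leq X}|a(\lambda)|^2=o(X^k)$, which contradicts the same proposition. \eop

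\medskip

We denote probability and expectation by $\Prb$ and $\Ex$. The next result shows that sums of cusps are often cusps.

\begin{prp}\label{moment}
Let $\kappa\neq0$ be a positive definite function on $\R$ and $r$ a random variable with finitely many real values. Let $r_1,\dots,r_{2m}$ be independent copies of $r$ and $t=r_1-r_2+\dots+r_{2m-1}-r_{2m}$. Then
\[ \Ex|\kappa(t)|\geq\kappa(0)^{1-2m}\big(\Ex|\kappa(r)|\big)^{2m}\, . \]
\end{prp}
{\em Proof:} By Bochner's theorem $\kappa(x)=\int\xi(x)\,d\sigma(\xi)$ for a positive measure $\sigma$ of mass $\kappa(0)$ on the dual of the discrete group $\R$. Choose $\varepsilon(x)$ of absolute value $1$ with $\varepsilon(x)\kappa(x)=|\kappa(x)|$ and put $P(\xi)=\Ex\,\varepsilon(r)\xi(r)$. Then $\int P\,d\sigma=\Ex|\kappa(r)|$ and $\int|P|^{2m}d\sigma\leq\Ex|\kappa(t)|$. Now apply H\"older's inequality. \eop

\section{Denominators of cusps}\label{denom}

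In this section we attach denominator ideals to the cusps of a non-arithmetic group and study their distribution.

\medskip

We assume that $0$ and $\infty$ are cusps of $\Gamma$. We call $\Gamma$ {\em arithmetic} if its conjugate by some diagonal matrix is commensurable with $\SL_2(\Z)$. For groups with these two cusps this is the usual notion. Throughout the section $\Gamma$ is not arithmetic.

\begin{prp}\label{special}
After conjugating $\Gamma$ by a diagonal matrix and passing to a torsion-free subgroup of finite index, there are a ring $R\subset\R$ containing the entries of $\Gamma$ and the finite cusps, a ring homomorphism $\varphi:R\to\R$ and a number field $K\subset\R$ with the following properties:
\begin{itemize}
\item[i)] $\varphi$ maps $\Gamma$ isomorphically onto a discrete subgroup of $G$ contained in $\SL_2(K)$, and it maps the finite cusps injectively into $K$.
\item[ii)] $\varphi(\Gamma)$ is Zariski-dense in $\operatorname{Res}_{K/\Q}\SL_2$.
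\item[iii)] $\varphi(\Gamma)$ is unbounded at a place $v_1$ of $K$ different from the place $v_0$ given by $K\subset\R$.
\end{itemize}
\end{prp}
{\em Proof:} We can assume that $\Gamma$ is torsion-free and contains $T^1$. Let $\Gamma^{(2)}$ be the subgroup generated by the squares. Its trace field $F$ is generated by the squared traces of any subgroup of finite index, and the $F$-span of $\Gamma^{(2)}$ is a quaternion algebra over $F$ (see \cite{MR}, Chapter 3). This algebra is $M_2(F)$ because it contains $T^2$ and a non-trivial lower triangular unipotent matrix. If all traces of $\Gamma^{(2)}$ were in $\Z$, its $\Z$-span would be an order in $M_2(\Q)$ and $\Gamma$ would be arithmetic. So some trace of $\Gamma^{(2)}$ is not in $\Z$.

The ring $R_0$ generated by the entries of $\Gamma$ is finitely generated. Its homomorphisms to $\R$ are the real points of an affine variety over $\Q$, and those with algebraic values are dense. We choose such a homomorphism $\varphi$ close to the inclusion. Then the above trace is not mapped into $\Z$. Furthermore $\varphi$ preserves parabolic elements, and a sufficiently small deformation of $\Gamma$ with this property is faithful and discrete (see \cite{Ma}, Section 9). Let $K$ be the trace field of $\varphi(\Gamma^{(2)})$. As above $\varphi(\Gamma^{(2)})\subset\SL_2(K)$. We replace $\Gamma$ by $\Gamma^{(2)}$ and extend $\varphi$ to the localisation $R$ of $R_0$ at $\ker\varphi$.

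A finite cusp $x$ is fixed by a unipotent element $u\neq1$ of $\Gamma$, and $x=a/c$ where $(a,c)$ is the first column of $u-1$. Since $\varphi(u)$ does not commute with $T^2$, we have $\varphi(c)\neq0$. Hence $x\in R$ and $\varphi(x)\in K$ is the fixed point of $\varphi(u)$. Non-trivial unipotent elements commute if and only if they have the same fixed point. This proves i).

Over $\C$ the group $\operatorname{Res}_{K/\Q}\SL_2$ is a product of copies of $\SL_2$, and the Zariski closure of $\varphi(\Gamma)$ projects onto each of them. If it were proper, two embeddings of $K$ would agree on the squared traces of a subgroup of finite index by Goursat's lemma. This is impossible, which gives ii).

If $K\neq\Q$, we can take for $v_1$ any archimedean place other than $v_0$ since $T^2\in\varphi(\Gamma)$. If $K=\Q$, we take a prime dividing the denominator of a trace. \eop

\medskip

We keep this notation. By strong approximation \cite{Wf} there is an integer $q_0$ such that, with $\OO=\OO_K[1/q_0]$, the group $\varphi(\Gamma)$ lies in $\SL_2(\OO)$ and maps onto $\SL_2(\OO/\fq)$ for all ideals $\fq\neq0$. Let $S$ be the set of places of $K$ which are archimedean or divide $q_0$. It contains $v_0$ and $v_1$. We normalise the absolute values so that $\Nm(x\OO)=\prod_{v\in S}|x|_v$.

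The {\em denominator} of $x\in K$ is the ideal $\fc(x)=\{c\in\OO\,|\,cx\in\OO\}$. For $x,x'\in\PP^1(K)$ we write $x\equiv x'\bmod\fq$ if their images in $\PP^1(\OO/\fq)$ agree. Let $x,x'\in K$ and let $\fp$ be a prime of $\OO$. If $a=\ord_\fp\fc(x)$, $b=\ord_\fp\fc(x')$ and $s\leq\infty$ is maximal with $x\equiv x'\bmod\fp^s$, then
\begin{equation}\label{chordal}
\ord_\fp(x-x')=s-a-b\, .
\end{equation}
In particular $s=\min(a,b)$ if $a\neq b$. For an integral linear combination $t$ of finite cusps, denominators and congruences always refer to $\varphi(t)\in K$.

First we count the cusps in a congruence class. The method is that of \cite{BGS}.

\begin{prp}\label{count}
For each integer $B\geq1$ there is an $\eta>0$ with the following property. Let $J$ be a bounded interval, $\fq$ an ideal with $\ord_\fp\fq\leq2B$ for all $\fp$, $x\in\PP^1(K)$ and $H\geq1$. Then the number of cusps $t\in J$ with $h(t)\leq H$ and $t\equiv x\bmod\fq$ is
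\[ \ll_{J,B}\;H^2\Nm(\fq)^{-1}+H^{2-\eta}\Nm(\fq)^2\, . \]
\end{prp}
{\em Proof:} Let $\Gamma_\fq$ be the kernel of $\Gamma\to\SL_2(\OO/\fq)$ and $I\leq\Nm(\fq)^3$ its index. Salehi Golsefidy has shown that the reductions of a finitely generated infinite subgroup of $\operatorname{GL}_n(\Z[1/q_0])$ with connected perfect Zariski closure, modulo the integers prime to $q_0$ with bounded exponents, form a family of expanders (\cite{SG}, Theorem 1). By Proposition \ref{special} ii) this applies to $\varphi(\Gamma)$. Hence the groups $\Gamma/\Gamma_\fq$ are expanders. The comparison principle of Brooks and Burger, which also holds for surfaces of finite area (see \cite{EHK}), implies that the Laplacians of the surfaces $\Gamma_\fq\backslash\mathcal H$ have a uniform spectral gap.

Consider on $L^2(\Gamma_\fq\backslash\mathcal H)$ the operator which integrates over hyperbolic discs of radius $2\log H+O(1)$. It has norm $O(H^2)$ on the constants. By the spectral gap it has norm $O(H^{2-\eta})$ on their orthogonal complement. Its matrix coefficients for the characteristic functions of small discs around points of $\Gamma i$ show that each coset of $\Gamma_\fq$ contains $O(H^2/I+H^{2-\eta})$ elements $\gamma$ with $\|\gamma\|\ll H$.

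A cusp $t\in J$ of height at most $H$ is of the form $\gamma x_j$ where $x_j$ is one of finitely many representatives. Changing $\gamma$ by the stabiliser of $x_j$ we can assume $\|\gamma\|\ll_JH$. The congruence restricts $\gamma$ to $I/|\PP^1(\OO/\fq)|\leq I/\Nm(\fq)$ cosets. Multiplying the two bounds gives the statement. \eop

\medskip

Next we construct random cusps of height about $C$ whose denominators have norm about $C^\beta$ with $\beta>1$. For $\SL_2(\Z)$ one would have $\beta=1$. We write $X\lesssim Y$ if $X\leq C^{o(1)}Y$ for $C\to\infty$, uniformly in the cusps and ideals involved. The {\em $B$-full part} of an ideal is the product of its primary components with exponent at least $B$.

\begin{prp}\label{random}
Let $k>0$ and $f\in M_k(\Gamma)$ with $\kappa_f(0)\neq0$. Then there are $\beta>1$, an integer $B$, a sequence of numbers $C\to\infty$ and for each $C$ a random finite cusp $r$ with the following properties, where $|\fq|=\Nm(\fq)^{1/\beta}$:
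\begin{itemize}
\item[i)] $r$ takes $\lesssim C^2$ values. They lie in a bounded interval independent of $C$ and satisfy $|\kappa_f(r)|\gtrsim C^{-k}$.
\item[ii)] $C\lesssim|\fc(r)|\lesssim C$, and the $B$-full part $\ff$ of $\fc(r)$ satisfies $|\ff|\lesssim1$.
\item[iii)] $\Prb(r\equiv x\bmod\fq)\lesssim|\fq|^{-1}+C^{-2}$ for all $\fq\neq0$ and $x\in\PP^1(K)$.
\end{itemize}
\end{prp}
{\em Proof:} Furstenberg's discretisation of Brownian motion gives a probability measure $\mu$ with support $\Gamma$ and $\sum\mu(\gamma)\log\|\gamma\|<\infty$ for which the rotation invariant probability measure $\nu$ on $\PP^1(\R)$ is stationary (see \cite{F}, Theorem 3.2 in \cite{BL}, and \cite{DD}). Let $\delta$ be the hyperbolic distance from $i$ to $\gamma i$. Cutting the geodesic between these points at the boundaries of the horodiscs we write $\gamma$ as a product of $O(1+\delta)$ factors. Each of them lies in a fixed finite set or is a power $u^{n}$ of one of finitely many parabolic elements, and the sum of the $\log|n|$ is $O(1+\delta)$. Since $\varphi$ preserves parabolic elements, $\log\|\varphi(\gamma)\|_v\ll1+\log\|\gamma\|$. So $\mu$ has a finite first moment at all $v\in S$.

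Let $g_1,g_2,\dots$ be independent with law $\mu$, $\gamma_n=g_n\cdots g_1$ and $\ev=\binom01$. All our representations of $\Gamma$ are strongly irreducible. Hence almost surely
\[ \tfrac1n\log\|\gamma_n\ev\|\to\alpha\, ,\qquad\tfrac1n\log\|\varphi(\gamma_n)\ev\|_v\to\alpha_v \]
with constants $\alpha,\alpha_v\geq0$. By Furstenberg's theorem the exponent of an unbounded representation is positive (see \cite{BQ}, Chapter 4, for both statements over local fields). So $\alpha>0$ and $\alpha_{v_1}>0$. We put
\[ \beta=\sum_{v\in S}\alpha_v/\alpha\qquad\text{and}\qquad C=e^{n\alpha}\, . \]
Call $\gamma\in\Gamma$ {\em $j$-typical} if $\log\|\gamma\ev\|$ and the $\log\|\varphi(\gamma)\ev\|_v$, $v\in S$, differ from $j\alpha$ and $j\alpha_v$ by at most $\varepsilon_nn$. If $\varepsilon_n\to0$ slowly enough, the probability of the event $\Omega$ that $\gamma_j$ is $j$-typical for all $0\leq j\leq n$ tends to $1$.

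The cusp $\gamma0$ determines $\gamma\ev$ up to sign. We claim that
\begin{equation}\label{atom}
\Prb(\gamma_j\ev=\pm w)\ll\|w\|^{-2}
\end{equation}
for all $j$ and $w\neq 0$. Suppose $\gamma\ev=\pm w$. At least half of the unit vectors $\xi$ satisfy $\|\gamma\xi\|\geq\|w\|/\sqrt2$. For these the lines through $\gamma\xi$ and $w$ form an angle $O(\|w\|^{-2})$. Since $\nu$ is stationary, the probability in question is at most twice the measure of an arc of this length.

By (\ref{atom}) the cusp $\gamma_n0$ takes $\gtrsim C^2$ values on $\Omega$. The corresponding vectors $\varphi(\gamma_n)\ev$ are pairwise non-proportional. Shimizu's lemma for the discrete group $\varphi(\Gamma)$ shows that there are $\lesssim e^{2n\alpha_{v_0}}$ of them. Hence $\alpha_{v_0}\geq\alpha$ and $\beta>1$.

Let $\ell=\ell_g$ for some $g\in\wt G$ with first column $\ev$. Then $\ell(f)\neq0$. There is a finite set $\Sigma\subset\Gamma$ such that for each $\gamma\in\Gamma$ some $\gamma'\in\Sigma$ satisfies
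\begin{equation}\label{generic}
|\ell(f|\gamma'\gamma)|\gg1\, ,\qquad|d|\gg\|\gamma\ev\|\, ,\qquad|\varphi(d)|_v\gg\|\varphi(\gamma)\ev\|_v\ \text{ for all }v\in S
\end{equation}
where $d$ is the second coordinate of $\gamma'\gamma\ev$. To see this take a linear form $\ell'$ on $V_f$ of the same norm as $\ell$ and points $\xi\in\PP^1(\R)$, $\xi_v\in\PP^1(K_v)$. By Proposition \ref{neumann} there is a $\gamma'$ with $\ell'(f|\gamma')\neq0$, $\gamma'\xi\neq\infty$ and $\varphi(\gamma')\xi_v\neq\infty$ for all $v\in S$. These are open conditions on a compact space of data, so finitely many $\gamma'$ suffice with uniform lower bounds. We apply this to $\ell'(F)=\ell(F|\gamma)$ and the lines through $\gamma\ev$ and $\varphi(\gamma)\ev$.

For each large $n$ we fix a $\gamma'\in\Sigma$ such that, with probability $\gg1$, the event $\Omega$ occurs and (\ref{generic}) holds for $\gamma=\gamma_n$. We condition on this and put $r=\gamma'\gamma_n0$. Then i) follows from (\ref{generic}), Proposition \ref{kappa} and the bound on the number of short vectors in $\Lambda$. The vector $\varphi(\gamma'\gamma_n)\ev$ is unimodular, so $\fc(r)=\varphi(d)\OO$. This gives the first part of ii).

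We prove iii). If $\gamma$ and $\tilde\gamma$ are $j$-typical and $\gamma0\neq\tilde\gamma0$, then the determinant of $\varphi(\gamma)\ev$ and $\varphi(\tilde\gamma)\ev$ generates a non-zero ideal of $\OO$ of norm at most $\Theta e^{2j\alpha\beta}$, where $\Theta\lesssim1$ is independent of $j$. Let $j\leq n$ be maximal with $\Theta e^{2j\alpha\beta}<\Nm(\fq)$. (If there is no such $j\geq0$, then $|\fq|\lesssim1$ and iii) is trivial.) Then distinct cusps $\gamma0$ with $j$-typical $\gamma$ are incongruent modulo $\fq$. Fix $g_{j+1},\dots,g_n$. The condition $r\equiv x\bmod\fq$ prescribes the class of $\gamma_j0$ modulo $\fq$, and hence on $\Omega$ the cusp $\gamma_j0$ itself. By (\ref{atom}) this has probability $\lesssim e^{-2j\alpha}\lesssim|\fq|^{-1}+C^{-2}$. The conditioning costs only a constant factor.

Finally choose $B>2\beta$. Then the sum of $|\ff|^{-1/2}$ over the $B$-full ideals converges. An ideal $\ff$ divides $\fc(r)$ if and only if $r\equiv\infty\bmod\ff$, and in that case $|\ff|\lesssim C$. So by iii) the $B$-full part of $\fc(r)$ satisfies $|\ff|>Y$ with probability $\lesssim Y^{-1/2}$. For a suitable $Y\lesssim1$ this is less than $1/2$, and we condition on the complementary event. \eop

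\section{Sums of cusps}

In this section we show that for a non-arithmetic group sums of cusps are too rarely cusps to be compatible with Proposition \ref{moment}. We use the notation of Proposition \ref{random}. Note that an ideal of norm at most $C^{O(1)}$ has $\lesssim1$ divisors.

\begin{prp}\label{spread}
Fix $j$ and $A$. Let $t=\pm r_1\pm\dots\pm r_j$ with independent copies $r_i$ of $r$ and fixed signs. Then for all $x\in K$ with $|\fc(x)|\leq C^A$
\[ \Ex\,|\fc(x-\varphi(t))|^{-1}\lesssim C^{-j}|\fc(x)|^{-1}\, . \]
In particular $\Ex\,|\fc(t)|^{-1}\lesssim C^{-j}$ and $\Prb(\varphi(t)=x)\lesssim C^{-j}|\fc(x)|^{-1}$.
\end{prp}
{\em Proof:} By induction and since $\fc(-x)=\fc(x)$, it suffices to consider $t=r$. Define $\fq$ by
\[ \fq\,\fc(x-\varphi(r))=\fc(x)\fc(r)\, . \]
In the notation of (\ref{chordal}) we have $\ord_\fp\fq=\min(s,a+b)\leq2\min(a,b)$. Hence $r\equiv x\bmod\fq$, and $\fq$ divides both $\fc(x)^2$ and $\fc(r)^2$. In particular $|\fq|\lesssim C^2$. Proposition \ref{random} gives
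\[ \Ex\,|\fc(x-\varphi(r))|^{-1}\lesssim\sum_{\substack{\fq\,|\,\fc(x)^2\\|\fq|\lesssim C^2}}\Prb(r\equiv x\bmod\fq)\,\frac{|\fq|}{C\,|\fc(x)|}\lesssim\frac1{C\,|\fc(x)|}\, . \]
The last two statements follow by taking $x=0$ and from $\fc(0)=\OO$. \eop

\begin{thm}\label{arith}
Let $0<k<1$ and $f\in M_k(\Gamma)$. Suppose $\kappa_f$ is positive definite and not identically zero. Then $0$ is a cusp and $\Gamma$ is arithmetic.
\end{thm}
{\em Proof:} We have $\kappa_f(0)>0$, so $0$ is a cusp. Suppose $\Gamma$ is not arithmetic. The hypothesis is preserved by rescaling and by passing to subgroups of finite index. Hence the results of Section \ref{denom} apply. Since $\beta>1$, there is a $\delta>0$ such that
\[ \rho=2\beta(1-B\delta)-2-2\delta\qquad\text{satisfies}\qquad(1-k/2)\rho>\delta\, . \]
Let $m$ be a large fixed integer, $H=C^{2m}$ and $t=r_1-r_2+\dots-r_{2m}$. The values of $t$ lie in a bounded interval. We put $h(t)=\infty$ if $t$ is not a cusp. Propositions \ref{kappa}, \ref{moment} and \ref{random} imply
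\begin{equation}\label{lower}
\Ex\,h(t)^{-k}\gtrsim H^{-k}\, .
\end{equation}
We split the expectation into three parts and show that each is smaller than $H^{-k}$ by a power of $C$.

The values with $h(t)>HC^\delta$ contribute at most $H^{-k}C^{-k\delta}$.

Next we consider the values with $D\leq|\fc(t)|<2D$ where $D\leq HC^{-\delta}$ is a power of $2$. By Proposition \ref{spread} their total probability is $\lesssim D/H$ and each of them has probability $\lesssim1/(DH)$. We use the first bound if $h(t)>D$, and the second together with (\ref{rearr}) if $h(t)\leq D$. The contribution is
\[ \lesssim\frac DH\,D^{-k}+\frac1{DH}\,D^{2-k}=\frac{2D^{1-k}}H\, . \]
Since $k<1$, the sum over $D$ is $\lesssim H^{-k}C^{-(1-k)\delta}$.

It remains to consider the set $X$ of values with $h(t)\leq HC^\delta$ and $|\fc(t)|>HC^{-\delta}$. Write such a value as $t=r_1-t'$. Then $|\fc(t')|\lesssim H/C$ and $\fc(t)$ divides the least common multiple of $\fc(r_1)$ and $\fc(t')$. Hence the greatest common divisor $\mathfrak g$ of these two ideals satisfies $|\mathfrak g|\lesssim C^\delta$. Let $\fd$ be the product of the primary components of $\fc(r_1)$ which have exponent less than $B$ and are prime to $\mathfrak g$. Then
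\[ C^{1-B\delta}\lesssim|\fd|\lesssim C\, . \]
At the primes dividing $\fd$ the element $\varphi(t')$ is integral, so (\ref{chordal}) gives $t\equiv r_1\bmod\fd^2$. There are $\lesssim C^2$ pairs $(r_1,\fd)$. Proposition \ref{count} shows
\[ |X|\lesssim C^2\big((HC^\delta)^2C^{-2\beta(1-B\delta)}+(HC^\delta)^{2-\eta}C^{4\beta}\big)\, . \]
The exponent $\eta$ does not depend on $m$. For large $m$ the first term dominates and $|X|\lesssim H^2C^{-\rho}$. Each element of $X$ has probability $\lesssim H^{-2}C^\delta$. By (\ref{rearr}) the contribution of $X$ is
\[ \lesssim H^{-2}C^\delta\,(H^2C^{-\rho})^{1-k/2}=H^{-k}C^{\delta-(1-k/2)\rho}\, . \]

The three estimates contradict (\ref{lower}). \eop

\section{Types}

In this section we decompose the space $M_k=M_k(\SL_2(\Z))$ according to the action of small congruence subgroups and characterise the component containing the theta series.

\medskip

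The inverse image of $\SL_2(\Q)$ in $\wt G$ acts on $M_k$ by $F\mapsto F|g^{-1}$, and $z$ acts as $e(k)$. We consider the finite-dimensional unitary representations of the groups $\wt\Gamma(N)$ on which $z$ acts as $e(k)$ and which are irreducible on $\wt\Gamma(N')$ for all multiples $N'$ of $N$. We identify two of them if they are isomorphic on some $\wt\Gamma(N')$ and call the classes {\em types} of weight $k$. For $f\in M_k$ the number of irreducible summands of $V_f$ under $\wt\Gamma(N)$ is bounded. So for suitable $N$ each summand represents a type. This gives a decomposition into isotypic components
\[ M_k=\bigoplus_\pi M_k[\pi]\, . \]
The group $\SL_2(\Q)$ acts on the types by conjugation, and the components are permuted accordingly. The stabiliser $H_\pi$ of a type $\pi$ contains some $\Gamma(N)$. We call $\pi$ {\em large} if the closure of $H_\pi$ in $\SL_2(\A_f)$ is not compact, where $\A_f$ denotes the finite adeles, and {\em small} otherwise.

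For example the multiplier system of $\sum_{n\in\Z}e(n^2\tau)$ defines a type $\chi_\theta$ of weight $1/2$. By the transformation theory of theta series it is fixed by $\SL_2(\Q)$. The elements of $M_{1/2}[\chi_\theta]$ are the usual modular forms of weight $1/2$ on congruence subgroups. The theorem of Serre and Stark \cite{SS} says that they are the finite linear combinations of unary theta series.

\begin{prp}\label{csp}
Let $p$ be a prime and $\Delta$ a subgroup of finite index in $\SL_2(\Z[1/p])$. Then every homomorphism from $\Delta$ to a compact Lie group is trivial on some $\Gamma(N)$.
\end{prp}
{\em Proof:} For suitable $n,j\geq1$ the element $T^n$ is conjugate in $\Delta$ to its $p^{2j}$-th power. Hence its image has finite order and the kernel is infinite. An infinite normal subgroup of $\Delta$ has finite index and contains a congruence subgroup \cite{Se}. \eop

\begin{thm}\label{large}
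Let $\pi$ be a large type of weight $0<k<1$. Then $k=1/2$ and $\pi=\chi_\theta$.
\end{thm}
{\em Proof:} Let $H=H_\pi\supset\Gamma(N)$. Its closure $\overline H$ is open and $H=\overline H\cap\SL_2(\Q)$. The open subgroup $\overline H\cap\SL_2(\Q_p)$ of $\SL_2(\Q_p)$ is normalised by the projection of $\overline H$. A proper open subgroup of $\SL_2(\Q_p)$ is compact and not normal. If all these intersections were proper, their normalisers would therefore be compact, and equal to $\SL_2(\Z_p)$ for $p\nmid N$. Then $\overline H$ would be compact. So $\overline H$ contains $\SL_2(\Q_p)$ for some $p$, and $H$ contains a subgroup $\Delta$ of finite index in $\SL_2(\Z[1/p])$.

For $g\in H$ there is a unitary operator which intertwines $\pi$ and its conjugate by $g$ on some $\wt\Gamma(N')$. By Schur's lemma it is unique up to a scalar. We obtain a projective unitary representation of $H$ which is given by $\pi$ on some $\Gamma(N')$. Proposition \ref{csp} shows that $\pi$ is scalar on a smaller congruence subgroup. Hence $\pi$ is represented by a character $\chi$.

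We use the following construction. Let $\omega$ be a character of $\wt\Gamma(N)$ whose type is fixed by a group $H'$ with $\Gamma(N)\subset H'\subset\SL_2(\Q)$. We complete
\[ (\wt{H'}\times\U(1))/\langle(z,\omega(z)^{-1})\rangle \]
with respect to the subgroups $\{(\gamma,\omega(\gamma)^{-1})\,|\,\gamma\in\wt\Gamma(N')\}$. They define a group topology because the type is fixed. The result is a topological central extension $E(\omega)$ of $\overline{H'}$ by $\U(1)$. It comes with a homomorphism $\iota:\wt{H'}\to E(\omega)$ lifting the inclusion of $H'$ and a continuous splitting $s$ over the closure of $\Gamma(N)$ such that
\[ \iota(\gamma)=\omega(\gamma)s(\gamma)\qquad\text{for }\gamma\in\wt\Gamma(N)\, . \]
The construction is multiplicative in $\omega$ and compatible with conjugation.

Suppose that $\omega(z)=1$, that $\overline{H'}\supset\SL_2(\Q_p)$ and that $E(\omega)$ splits continuously over $\SL_2(\Q_p)$. We claim that $\omega$ is trivial on a congruence subgroup. Let $U$ be a small compact open subgroup of the restricted product of the $\SL_2(\Q_l)$, $l\neq p$. The lift of $\SL_2(\Q_p)$ commutes with $s(U)$ because $\SL_2(\Q_p)$ is perfect. So there is a continuous splitting $s'$ over $\SL_2(\Q_p)\times U$. The quotient $\iota/s'$ is a character of a subgroup of finite index in $\SL_2(\Z[1/p])$, and $s'/s$ is a continuous character of a compact open subgroup of $\SL_2(\A_f)$. Both are trivial on some $\Gamma(N')$, the first by Proposition \ref{csp}. Their product is $\omega$, which proves the claim.

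Now let $g\in\SL_2(\Q)$ and $\chi^g(\gamma)=\chi(g\gamma g^{-1})$. We take $\omega=\chi^g/\chi$ and $H'=H\cap g^{-1}Hg$. Conjugation by $g$ is an inner automorphism of $\SL_2(\Q_p)$. Hence $E(\chi^g)$ and $E(\chi)$ are isomorphic over $\SL_2(\Q_p)$, and $E(\omega)$ splits there. By the claim $g$ fixes the type of $\chi$. So $H=\SL_2(\Q)$.

It follows that $(\wt G\times E(\chi))/\langle(z,\iota(z))\rangle$ is a topological central extension of $\SL_2(\A)$ by $\U(1)$. The map $\gamma\mapsto(\gamma,\iota(\gamma))$ splits it over $\SL_2(\Q)$. Its restriction to $G$ is obtained from $\wt G$ by $z\mapsto e(-k)$. By Moore's theorem (\cite{Mo}, see also \cite{PR}) the extensions of $\SL_2(\A)$ by $\U(1)$ which split over $\SL_2(\Q)$ form a group of order $2$. The non-trivial one is Weil's metaplectic group and does not split over $G$. Hence $e(2k)=1$, i.e.\ $k=1/2$.

Finally we apply the same argument to $\omega=\chi/\chi_\theta$. Here $\omega(z)=1$, so the corresponding extension of $\SL_2(\A)$ splits over $G$ and is therefore trivial. Then $E(\omega)$ splits, and the claim shows that $\chi$ and $\chi_\theta$ have the same type. \eop

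\section{The main theorem}

In this section we show that a positive form in $M_k$ has no components of small type and deduce the classification. We assume that $0<k<1$. For $x\in\Q/\Z$ the height $h(x)$ is the order of $x$.

\begin{prp}\label{energy}
We have
\[ \sum_{\substack{x,x'\in\Q/\Z\\h(x),\,h(x')\leq C}}h(x-x')^{-k}\ll C^{4-2k}\, . \]
\end{prp}
{\em Proof:} The function $s(l)=\sum_{d|l}d^{k-1}$ is submultiplicative and satisfies $\sum_{l\leq X}s(l)\ll X$. Let $c=ga$ and $c'=gb$ with $\gcd(a,b)=1$, and $l=gab$. If $x$ and $x'$ run through $c^{-1}\Z/\Z$ and $c'^{-1}\Z/\Z$, then $x-x'$ runs $g$ times through $l^{-1}\Z/\Z$. These pairs contribute at most
\[ g\sum_{d|l}d^{1-k}=g\,l^{1-k}s(l)\leq g^k(cc')^{1-k}s(g)s(a)s(b)\, . \]
The sum over $c,c'\leq C$ is $\ll C^{2-2k}\sum_gg^ks(g)(C/g)^2\ll C^{4-2k}$. \eop

\medskip

Let $f\in M_k$ with $f|T^1=e(\alpha)f$, so that the exponents of $f$ lie in $\alpha+\Z$. We write
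\[ f=f_\theta+u \]
where $f_\theta$ is the sum of the components of large type and $u$ the sum of the components of small type. Both have exponents in $\alpha+\Z$. Let $\Pi$ be the finite set of types occurring in $u$. For a small type $\pi$ the group $\{r\in\Q\,|\,T^r\in H_\pi\}$ is relatively compact in $\A_f$ and so has bounded denominators. Hence there is an integer $N_0$ such that for $r\in\Q$
\begin{equation}\label{disjoint}
r\notin N_0^{-1}\Z\ \Longrightarrow\ f|T^r\text{ and }u|T^r\text{ have no component of type in }\Pi\, .
\end{equation}

\begin{prp}\label{singular}
If $\kappa_f$ is positive definite, then $\kappa_u=0$.
\end{prp}
{\em Proof:} The functions $e(-\alpha x)\kappa_f(x)$ and $\psi(x)=e(-\alpha x)\kappa_u(x)$ are defined on $\Q/\Z$ and are $O(h(x)^{-k})$. The first is positive definite. It is therefore equal to $\int e(xn)\,d\sigma(n)$ for a finite positive measure $\sigma$ on the dual group $\hat\Z$. We define functions on $\hat\Z$ by
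\[ P_C(n)=C^{-2}\sum_{h(x)\leq C}h(x)^{2k}\,\overline{\psi(x)}\,e(xn)\, . \]
They have $O(C^2)$ terms with coefficients $O(C^{k-2})$. Hence their $L^2$-norms for the Haar measure are $O(C^{k-1})$, and by Proposition \ref{energy} they are bounded in $L^2(\sigma)$. We choose a sequence $C\to\infty$ along which $P_C$ converges weakly in $L^2(\sigma)$ to a function $P$ and pointwise to $0$ on a Borel set $Y$ of full Haar measure. Then $P$ vanishes $\sigma$-almost everywhere on $Y$. So the measure $P\sigma$ is singular with respect to the Haar measure.

We calculate its Fourier coefficients. For a primitive vector $v\in\Z^2$ choose $g\in\wt\Gamma(1)$ with first column $v$. The pairing
\[ w(v)(F,F')=\ell_g(F)\,\overline{\ell_g(F')} \]
on $M_k$ depends only on $v$ and is equivariant in $v$. Let $w_C$ be its average as in Proposition \ref{farey}. Proposition \ref{kappa} gives for $r\in\Q$
\[ \int P_C(n)e(rn)\,d\sigma(n)=e(-\alpha r)\,w_C(f|T^r,u)\, . \]
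On a finite-dimensional invariant subspace of $M_k$ all limit points of $w_C$ are invariant pairings by Proposition \ref{farey}. Components of different types are orthogonal for such a pairing. By (\ref{disjoint}) the measure $P\sigma$ has only finitely many non-zero Fourier coefficients. Hence it is absolutely continuous. Since it is also singular, it vanishes.

We take $r=0$ and use $w_C(f_\theta,u)\to0$. It follows that $w_C(u,u)\to0$ along our sequence. Let $w_\infty$ be a corresponding limit point of $w_C$ on $V_u$. It is invariant and positive semi-definite, and $u$ is in its radical. So $w_\infty=0$. On the other hand the trace of $w(v)$ on $V_u$ is the square of the norm of $\ell_g$, which is independent of $v$. The trace of $w_\infty$ is $3/\pi^2$ times this number. Hence all $\ell_g$ vanish on $V_u$ and $\kappa_u=0$. \eop

\begin{thm}\label{main}
Let $\Gamma\subset\SL_2(\R)$ be a discrete subgroup of finite covolume with a cusp at $\infty$ and $f$ a positive modular form of weight $0<k<1$ for $\Gamma$. Then $k=1/2$. After a rescaling $\tau\mapsto t\tau$ with $t>0$ the group $\Gamma$ is commensurable with $\SL_2(\Z)$ and $f$ is a finite linear combination of unary theta series.
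\end{thm}
{\em Proof:} By Proposition \ref{posdef} and Theorem \ref{arith} we can assume that $\Gamma$ is commensurable with $\SL_2(\Z)$. Then $f\in M_k$. The components of $f$ in the eigenspaces of $T^1$ are obtained by sorting the exponents modulo $1$. They are positive or zero. So we can assume that
\[ f=\sum_{n\in\Z}a_n\,e((\alpha+n)\tau)=f_\theta+u \]
as above. By Theorem \ref{large} either $f_\theta=0$, or $k=1/2$ and $f_\theta$ is a linear combination of unary theta series. It remains to show that $u=0$. We know from Proposition \ref{singular} that $\kappa_u=0$.

If $f_\theta\neq0$, then $\alpha\in\Q$ and the integers $n$ occurring in $f_\theta$ are of the form $b_im^2-\alpha$ with $m\in\Z$ and finitely many $b_i\in\Q$. For fixed $i$ these lie in at most $(p+1)/2$ classes modulo each large prime $p$. Hence in all cases, for each $\varepsilon>0$, the integers occurring in $f_\theta$ are contained in a periodic set $Q\subset\Z$ of density at most $\varepsilon$. The characteristic function of $Q$ is a finite sum $\sum_rc_re(rn)$ over $r\in\Q\cap[0,1)$ with $|c_r|\leq\varepsilon$. For $F\in M_k$ with exponents in $\alpha+\Z$ the form
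\[ F_Q=\sum_rc_r\,e(-\alpha r)\,F|T^r\in M_k \]
consists of the terms of $F$ with $n\in Q$. We have
\[ f-f_Q=u-u_Q\, . \]
The left-hand side is positive or zero. The function $\kappa$ of the right-hand side vanishes. By Proposition \ref{posdef} both sides are zero, so $u=u_Q$.

Let $u_r$ be the sum of the components of $e(-\alpha r)\,u|T^r$ of type in $\Pi$. Projecting the identity $u=u_Q$ and using (\ref{disjoint}) we obtain
\[ u=\sum_{j=0}^{N_0-1}c_{j/N_0}\,u_{j/N_0}\, . \]
Neither $N_0$ nor the $u_{j/N_0}$ depend on $\varepsilon$. Letting $\varepsilon\to0$ we find $u=0$. \eop

\medskip

The assumption $k<1$ is essential for both halves of the proof. In Theorem \ref{arith} it makes the sums with small denominators negligible. In Proposition \ref{singular} it ensures that the functions $P_C$ are bounded for $\sigma$ and small for the Haar measure.

\section{Applications}

We give three consequences of Theorem \ref{main}. In the first two we also allow $k\leq0$. The maximum principle applied to $y^k\sum_j|F_j|^2$, for an orthonormal basis $F_j$ of $V_f$, shows that $M_0(\Gamma)=\C$ and $M_k(\Gamma)=0$ for $k<0$.

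\subsection*{A characterisation of the Weil representation}

For a positive-definite even lattice $L$ let $\theta_L$ be its theta function with values in $\C[L'/L]$ and $\rho_L$ the Weil representation under which it transforms.

\begin{thm}\label{weil}
Let $\rho$ be a finite-dimensional unitary representation of the inverse image of $\SL_2(\Z)$ in $\wt G$. Let $F\neq0$ be a holomorphic modular form of real weight $k<1$ for $\rho$ whose coordinates in some basis have non-negative coefficients. Then either $k=0$ and $F$ is an invariant of $\rho$, or $k=1/2$ and
\[ F=A_1\theta_{L_1}+\dots+A_s\theta_{L_s} \]
with positive-definite even lattices $L_i$ of rank $1$ and intertwining operators $A_i$ from $\rho_{L_i}$ to $\rho$.
\end{thm}
{\em Proof:} Suppose $k>0$. Theorem \ref{main} applied to the coordinates gives $k=1/2$ and such an expression with linear maps $A_i$. Since $F$ and the $\theta_{L_i}$ are modular, it remains valid if we replace each $A_i$ by $\rho(\gamma)^{-1}A_i\rho_{L_i}(\gamma)$. We average over the closure of the image of $\rho\oplus\rho_{L_1}\oplus\dots\oplus\rho_{L_s}$, which is a compact group. \eop

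\medskip
\noindent
In particular the subrepresentation spanned by the values of $F$ factors through a finite quotient of $\Mp_2(\Z)$ and is a sum of constituents of Weil representations. The intertwining operators from $\rho_{L_i}$ to a Weil representation $\rho_L$ are the invariants for the discriminant form of $L\oplus L_i(-1)$, and these are generated by the lifts of the fundamental invariants of \cite{MS}.

\subsection*{Jacobi forms of small weight}

Let $L$ be a positive-definite even lattice of rank $n$. The Jacobi theta functions of $L$ are
\[ \vartheta_{L,\gamma}(\tau,\mathfrak z)=\sum_{\alpha\in\gamma+L}e(\tau\alpha^2/2+(\alpha,\mathfrak z)) \]
where $\gamma\in L'/L$ and $\mathfrak z\in L\otimes\C$. We consider Jacobi forms of index $L$ and real weight $k$ which are invariant under $L\times L$, transform with a unitary multiplier system under a subgroup of finite index in $\SL_2(\Z)$ and are holomorphic at the cusps.

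\begin{thm}\label{jacobi}
Let $\phi\neq0$ be such a Jacobi form of weight $k<n/2+1$ with non-negative coefficients. Then either $k=n/2$ and $\phi$ is a linear combination of the $\vartheta_{L,\gamma}$, or $k=(n+1)/2$ and $\phi$ is a linear combination of restrictions to $L\otimes\C$ of Jacobi theta functions of lattices $L\oplus L_i$ with $L_i$ of rank $1$. In particular $\phi$ is a Jacobi form for a congruence subgroup.
\end{thm}
{\em Proof:} We have $\phi=\sum_\gamma f_\gamma\vartheta_{L,\gamma}$. Since the Weil representation is unitary, $f_\gamma\in M_{k-n/2}$. The coefficients of the $f_\gamma$ are coefficients of $\phi$, so each $f_\gamma$ is positive or zero. If $k\leq n/2$, then $k=n/2$ and the $f_\gamma$ are constant. Otherwise we apply Theorem \ref{main}. \eop

\subsection*{Sign changes}

In weight less than $1$ we can extend the theorem of Knopp, Kohnen and Pribitkin to forms which are not cusp forms, with a quantitative bound.

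\begin{thm}
Let $f=\sum a(\lambda)e(\lambda\tau)$ be a non-zero modular form of weight $0<k<1$ for $\Gamma$ with real coefficients. Suppose that $k\neq1/2$ or that no conjugate of $\Gamma$ is commensurable with $\SL_2(\Z)$. Then infinitely many coefficients are positive and infinitely many are negative. If $f$ is not a cusp form, then for both signs
\[ \liminf_{y\to0}\,y^k\sum_{\pm a(\lambda)>0}|a(\lambda)|\,e^{-2\pi\lambda y}>0\, . \]
\end{thm}
{\em Proof:} The first statement is Theorem \ref{main} for $f$ and $-f$. Suppose the second fails, say for the negative coefficients. Then $\kappa_f$ is positive definite, and it is non-zero by Proposition \ref{kappa}. By Theorem \ref{arith} we can assume that $\Gamma$ is commensurable with $\SL_2(\Z)$. The functions $\kappa$ of the components of $f$ in the eigenspaces of $T^1$ are also positive definite, and one of them is non-zero. By Proposition \ref{singular} there is a large type of weight $k$. Theorem \ref{large} gives $k=1/2$, which contradicts the assumption. \eop

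\medskip
\noindent
This applies for example to the powers $\big(\sum_{n\in\Z}e(n^2\tau)\big)^d$ with real $0<d<2$, $d\neq1$. It also applies to all forms of weight $0<k<1$ with real coefficients on the Hecke triangle groups $G(2\cos(\pi/q))$, $q\neq3,4,6,\infty$. So no non-zero Dirichlet series satisfying the corresponding functional equation of Hecke has non-negative coefficients.

\begin{thebibliography}{mmmm}
\setlength{\itemsep}{0pt}
\bibitem[BL]{BL} W.\ Ballmann, F.\ Ledrappier, {\em Discretization of positive harmonic functions on Riemannian manifolds and Martin boundary}, S\'emin.\ Congr.\ {\bf 1}, Soc.\ Math.\ France, Paris, 1996, 77--92
\bibitem[BQ]{BQ} Y.\ Benoist, J.-F.\ Quint, {\em Random walks on reductive groups}, Ergebnisse der Mathematik {\bf 62}, Springer, Cham, 2016
\bibitem[Be]{Be} G.\ Berger, {\em Hecke operators on noncongruence subgroups}, C.\ R.\ Acad.\ Sci.\ Paris {\bf 319} (1994), 915--919
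\bibitem[BGS]{BGS} J.\ Bourgain, A.\ Gamburd, P.\ Sarnak, {\em Generalization of Selberg's $3/16$ theorem and affine sieve}, Acta Math.\ {\bf 207} (2011), 255--290
\bibitem[CDT]{CDT} F.\ Calegari, V.\ Dimitrov, Y.\ Tang, {\em The unbounded denominators conjecture}, J.\ Amer.\ Math.\ Soc.\ {\bf 38} (2025), 627--702
\bibitem[D]{D} P.\ Deligne, {\em Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques}, C.\ R.\ Acad.\ Sci.\ Paris {\bf 287} (1978), A203--A208
\bibitem[DD]{DD} B.\ Deroin, R.\ Dujardin, {\em Lyapunov exponents for surface group representations}, Comm.\ Math.\ Phys.\ {\bf 340} (2015), 433--469
\bibitem[EL]{EL} L.\ Eberhardt, N.\ Levine, {\em Classification of $c=1$ CFTs}, arXiv:2609.16111, 2026
\bibitem[EHK]{EHK} J.\ S.\ Ellenberg, C.\ Hall, E.\ Kowalski, {\em Expander graphs, gonality, and variation of Galois representations}, Duke Math.\ J.\ {\bf 161} (2012), 1233--1275
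\bibitem[F]{F} H.\ Furstenberg, {\em Random walks and discrete subgroups of Lie groups}, Advances in Probability and Related Topics {\bf 1}, Dekker, New York, 1971, 1--63
\bibitem[HM]{HM} R.\ E.\ Howe, C.\ C.\ Moore, {\em Asymptotic properties of unitary representations}, J.\ Funct.\ Anal.\ {\bf 32} (1979), 72--96
\bibitem[KKP]{KKP} M.\ Knopp, W.\ Kohnen, W.\ Pribitkin, {\em On the signs of Fourier coefficients of cusp forms}, Ramanujan J.\ {\bf 7} (2003), 269--277
\bibitem[LO]{LO} N.\ Lev, A.\ Olevskii, {\em Quasicrystals and Poisson's summation formula}, Invent.\ Math.\ {\bf 200} (2015), 585--606
\bibitem[MR]{MR} C.\ Maclachlan, A.\ W.\ Reid, {\em The arithmetic of hyperbolic $3$-manifolds}, Graduate Texts in Mathematics {\bf 219}, Springer, New York, 2003
\bibitem[Ma]{Ma} A.\ Marden, {\em The geometry of finitely generated Kleinian groups}, Ann.\ of Math.\ {\bf 99} (1974), 383--462
\bibitem[Mo]{Mo} C.\ C.\ Moore, {\em Group extensions of $p$-adic and adelic linear groups}, Publ.\ Math.\ IH\'ES {\bf 35} (1968), 5--70
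\bibitem[MS]{MS} M.\ K.-H.\ M\"uller, N.\ R.\ Scheithauer, {\em The invariants of the Weil representation of $\SL_2(\Z)$}, arXiv preprint, 2022
\bibitem[N]{N} B.\ H.\ Neumann, {\em Groups covered by permutable subsets}, J.\ London Math.\ Soc.\ {\bf 29} (1954), 236--248
\bibitem[PR]{PR} G.\ Prasad, A.\ S.\ Rapinchuk, {\em Computation of the metaplectic kernel}, Publ.\ Math.\ IH\'ES {\bf 84} (1996), 91--187
\bibitem[SG]{SG} A.\ Salehi Golsefidy, {\em Super-approximation, II: the $p$-adic case and the case of bounded powers of square-free integers}, J.\ Eur.\ Math.\ Soc.\ {\bf 21} (2019), 2163--2232
\bibitem[Se]{Se} J.-P.\ Serre, {\em Le probl\`eme des groupes de congruence pour $\SL_2$}, Ann.\ of Math.\ {\bf 92} (1970), 489--527
\bibitem[SS]{SS} J.-P.\ Serre, H.\ M.\ Stark, {\em Modular forms of weight $1/2$}, Lecture Notes in Mathematics {\bf 627}, Springer, Berlin, 1977, 27--67
\bibitem[Sk]{Sk} N.-P.\ Skoruppa, {\em Jacobi forms of critical weight and Weil representations}, Modular forms on Schiermonnikoog, Cambridge Univ.\ Press, Cambridge, 2008, 239--266
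\bibitem[W]{W} A.\ Weil, {\em Sur certains groupes d'op\'erateurs unitaires}, Acta Math.\ {\bf 111} (1964), 143--211
\bibitem[Wf]{Wf} B.\ Weisfeiler, {\em Strong approximation for Zariski-dense subgroups of semi-simple algebraic groups}, Ann.\ of Math.\ {\bf 120} (1984), 271--315
\end{thebibliography}

\end{document}
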